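\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\avg}[1]{\frac1{|#1|}\int_{#1}}

\begin{document}

\title[Interpolation by solutions of the heat equation]{Interpolation by
bounded and by positive solutions of the heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, the interpolating sequences for the bounded solutions of
the heat equation are exactly the separated Carleson sequences. The separated
interpolating sequences for the cone of positive solutions are also
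characterized.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^\infty$ be the space of bounded temperatures, that is, of bounded
solutions of $\partial_tu=\Delta u$ in $\Rr^d\times(0,\infty)$, $d\ge1$. A
sequence of points $p_k=(x_k,t_k)$ is interpolating for $\T^\infty$ if every
bounded sequence of values has the form $\{u(p_k)\}$ with $u\in\T^\infty$. Put
$r_k=2\sqrt{t_k}$ and
\[
G_k(z)=e^{-(z-x_k)^2/r_k^2},\qquad K_k=\pi^{-d/2}r_k^{-d}G_k,
\]
where $z\in\Cc^d$ and $z^2=z\cdot z=\sum z_i^2$. Bounded temperatures are the
heat extensions of functions $h\in L^\infty(\Rr^d)$, and $u(p_k)=\int hK_k$.

Carleson \cite{C} described the interpolating sequences for bounded analytic
functions by a separation condition and a packing condition. Garnett \cite{G}
showed that the same conditions work for bounded harmonic functions, and Blasi
and Nicolau \cite{BN} used this to solve an interpolation problem for positive
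harmonic functions. All three theorems are planar. For harmonic functions in
$\Rr^{d+1}_+$, $d>1$, Carleson and Garnett \cite{CG} proved that the two
conditions are necessary, but in general they obtained interpolation only
after splitting the sequence into finitely many pieces. The same restriction
appears in \cite[\S6]{BN}. Planar function theory has no obvious substitute
there: even Privalov's uniqueness theorem fails for harmonic gradients
\cite{BW}.

We show that for the heat equation both problems have a complete solution in
all dimensions. Call $\{p_k\}$ separated, or $\eta$-separated, if for some
$\eta>0$
\begin{equation}\label{sep}
|x_j-x_k|+|r_j-r_k|\ge\eta\max(r_j,r_k),\qquad j\ne k .
\end{equation}

\begin{thm}\label{main}
Let $d\ge1$. A sequence $\{p_k\}$ is interpolating for $\T^\infty$ if and only
if it is separated and there is $\Gamma\ge1$ such that
\begin{equation}\label{carl}
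\sum_{x_k\in Q,\ r_k\le\ell(Q)}r_k^d\le\Gamma\,\ell(Q)^d
\end{equation}
for every cube $Q\subset\Rr^d$, where $\ell(Q)$ is the side length. In that
case values $\{w_k\}$ can be interpolated with
$\|u\|_\infty\le e^{C(d,\eta)\Gamma}\sup|w_k|$.
\end{thm}

No relation between $\eta$ and $\Gamma$ is assumed, and the exponential
dependence on $\Gamma$ cannot be improved. We also show that, for any
$1\le p<\infty$, the same two conditions characterize when the normalized
Gaussians $G_k$ are equivalent in $L^p(\Rr^d)$ to the usual basis of $\ell^p$.
For Gaussians of one fixed width and $p=2$ this stability is classical
\cite{NW}. Interpolation in parabolic Bloch spaces is studied in \cite{HY}.
Gaussians of different widths also occur in work on the identifiability of
mixtures, where one bounds the number of components \cite{LM}, assumes a large
separation \cite{ZM}, or keeps the parameters in a compact set \cite{NN}.

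A positive temperature may cease to exist after a finite time. So let $\T^+$
consist of the positive temperatures defined in some strip
$\Rr^d\times(0,\tau)$, $\tau\le\infty$, which contains the sequence. Let
$\beta(p_j,p_k)$ be the hyperbolic distance between $(x_j,r_j)$ and
$(x_k,r_k)$ in $\Rr^{d+1}_+$, normalized to equal $|\log_2(r_j/r_k)|$ when
$x_j=x_k$. Following \cite{BN}, call $\{p_k\}$ interpolating for $\T^+$ if
there is $\varepsilon>0$ such that all positive values with
\begin{equation}\label{lip}
|\log_2w_j-\log_2w_k|\le\varepsilon\beta(p_j,p_k)\quad\text{for all }j,k
\end{equation}
are interpolated by a function of $\T^+$.

\begin{thm}\label{pos}
Let $d\ge1$. A separated sequence $\{p_k\}$ is interpolating for $\T^+$ if and
only if there are $M>0$ and $0<\alpha<1$ such that
\begin{equation}\label{dens}
\sum_{k:\ r_k\le r_n}r_k^{\alpha d}\,e^{-|x_k-x_n|^2/r_n^2}\le Mr_n^{\alpha d}
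\qquad\text{for all }n .
\end{equation}
\end{thm}

Our proofs use the Gaussian form of the kernel in an essential way. They do
not decide the corresponding questions for harmonic functions.

The difficult implication is the sufficiency in Theorem~\ref{main}. By duality
one has to show that a sum of Gaussians, spread over arbitrarily many scales,
cannot nearly cancel. In the plane such cancellation is ruled out by Jensen's
inequality, and we prove a substitute for it. Let
$W_R(x)=c_dR^3(R+|x|)^{-d-3}$, normalized to have integral one.

\begin{thm}\label{jensen}
Let $f=\sum c_kG_k$ be a finite sum over $\eta$-separated points, with
$x_0=0$ and $r_0=|c_0|=1$, and let $F=\sum|c_k|G_k$. Assume that $M\ge2$,
\[
\int F^{1/2}W_1\le M^{1/2},\qquad
\sum_{|x_k|\le\rho,\ r_k\le1}r_k^d\le b\rho^d\quad(\rho\ge1).
\]
If $R^2\ge C(d,\eta)(b+\log M)$, then
$\int\log|f|\,W_R\ge-C(d)R^2$.
\end{thm}

We add the Gaussians one dyadic scale at a time, widest first, and follow the
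logarithmic integral of the partial sums. Each scale produces a gain, where
the new terms dominate, and a loss, where terms cancel. The losses are
controlled in three steps.

\medskip

1. If the widths are comparable, derivatives of high order of a separated sum
do not cancel. We select a maximal term at a complex point, in the spirit of
Wiman--Valiron theory, and pass to an exponential sum.

\medskip

2. At each scale a stopping time divides $\Rr^d$ into cubes adapted to the
growth of the partial sum. The total growth is bounded by the gains and the
losses. The use of doubling indices of holomorphic extensions goes back to
Donnelly and Fefferman \cite{DF}.

\medskip

3. By step 1, a substantial loss forces the partial sums to be very flat at
some point, and such points form a porous set. Hence the losses are at most a
small fraction of the total growth, plus a multiple of $b$. This counting of
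bad subcubes is inspired by Logunov's \cite{L}.

\medskip

Sections~\ref{nec} and \ref{suf} prove Theorems~\ref{main} and \ref{jensen}.
Section~\ref{equiv} treats $L^p$ and the sharpness of the constant,
Section~\ref{secpos} proves Theorem~\ref{pos}, and Section~\ref{uniq} gives a
uniqueness theorem of Privalov type. Constants $C,c>0$ depend only on $d$
unless other parameters are shown, and may differ at each occurrence.

\section{Necessity}\label{nec}

By the open mapping theorem and duality, $\{p_k\}$ is interpolating for
$\T^\infty$ if and only if there is $A_0$ such that
\begin{equation}\label{dual}
\sum|\lambda_k|\le A_0\Big\|\sum\lambda_kK_k\Big\|_1
\end{equation}
for all finite sums. The best $A_0$ is the interpolation constant.

\begin{proof}[Proof of the necessity in Theorem~\ref{main}]
We have $\|K_j-K_k\|_1\ge2/A_0$ for $j\ne k$, which gives \eqref{sep} by
scaling and continuity. For \eqref{carl} we use the classical averaging over
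signs (compare \cite{V}). Take finitely many indices with $x_k\in Q$ and
$r_k\le\ell(Q)$, and put $s=\sum\|G_k\|_1=\pi^{d/2}\sum r_k^d$. Averaging
\eqref{dual} over the sums $\sum\pm G_k$ gives
\[
s\le A_0\int\Big(\sum G_k^2\Big)^{1/2}
\le A_0s^{1/2}\Big(\int\max G_k\Big)^{1/2}.
\]
Since $\max G_k(x)\le\exp(-\dist(x,Q)^2/\ell(Q)^2)$, we get
$s\le CA_0^2\ell(Q)^d$.
\end{proof}

\section{Sufficiency of Conditions (\ref{sep}) and (\ref{carl})}\label{suf}

Let $D(x,\rho)\subset\Cc^d$ be the closed polydisc of center $x$ and radius
$\rho$. For an entire function $H$ put
$\M(H;x,\rho)=\log\max_{D(x,\rho)}|H|$; this is a convex function of
$\log\rho$. On $\Rr^d$ write $\phi_k=\log|c_kG_k|$, so that
\[
|c_kG_k(x+iw)|=\exp\big(\phi_k(x)+|w|^2/r_k^2\big).
\]

\subsection{First Step}

Given $y\in\Rr^d$ and a positive integer $m$, put
\[
[H]_\sigma=\sigma^{-2m}\max_{D(y,\sigma\sqrt m)}|H|,\qquad
s_k=r_k\Big(1+\frac{|y-x_k|^2}{mr_k^2}\Big)^{-1/2},
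\]
and $a_k=e^{\phi_k(y)}s_k^{-2m}$. Expanding the exponent of $G_k$ at $y$ gives
\begin{equation}\label{one}
[c_kG_k]_{s_k}\le C^ma_k .
\end{equation}

\begin{lem}\label{nocancel}
There is $C_0=C_0(d)\ge1$ with the following property. Let $K\ge1$ and
$m\ge m_0(d,\eta,K)$. Let $S=\sum c_kG_k$ be a finite sum over
$\eta$-separated points with
\[
1/K\le r_k\le K,\qquad \phi_k(y)\le Km-|y-x_k|^2/K .
\]
If $S=H_1-H_2$ with $H_1,H_2$ entire, and $\sigma_1,\sigma_2\ge1/K$, then
\[
\sum a_k\le C_0^m\big([H_1]_{\sigma_1}+[H_2]_{\sigma_2}\big)+e^{-Km}.
\]
\end{lem}

\begin{proof}
Take $y=0$. In this proof $C'$, $c'$ and $O(\cdot)$ may depend on
$d,\eta,K$. Put $\delta=1/(8K)$ and $D=D(0,4\delta\sqrt m)$. Cauchy's
estimates give $|\Delta^mH|\le C^mm^m[H]_\sigma$ on $D$ for $\sigma\ge1/K$.
Both $a_k$ and $[c_kG_k]_1$ are at most
$\exp(C'm+C'\sqrt m|x_k|-|x_k|^2/K)$. By separation, their sums over
$|x_k|>K_1\sqrt m$ are at most $e^{-K_1m}$ if $K_1$ is large, so these terms
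can be discarded. There remain $O(m^{d/2})$ terms, with $|x_k|=O(\sqrt m)$,
and it suffices to prove that
\begin{equation}\label{goal}
\max_D|\Delta^mS|\ge c^mm^m\max a_k .
\end{equation}

\medskip
{\bf i) A single term.} Let $P$ be the monic Laguerre polynomial of degree $m$
and parameter $d/2-1$. Its zeros $\xi_i$ lie in $(0,Cm)$, it solves
$qP''+(d/2-q)P'+mP=0$, and the generating function gives
\[
E_k:=c_k\Delta^mG_k=c_k(4/r_k^2)^mP(q_k)e^{-q_k},\qquad
q_k=(z-x_k)^2/r_k^2 ;
\]
see \cite[Ch.~V, VI]{Sz}. For the Laguerre probability measure, every monic
polynomial of degree $m-1$ has squared $L^2$ norm at least
$(m-1)!\,(d/2)_{m-1}$. Apply this to $(P(\xi)-P(q))/(\xi-q)$ and compute the
norm by Gauss quadrature at the $\xi_i$. We get $|P(q)|\ge c^mm^m$ when
$\dist(q,\Rr_+)\ge1$, and hence $|P(q)|\ge c^m(m+|q|)^m$ for these $q$.

Let $\Omega$ be the set of $z=x+iw$ with $|x|\le\delta\sqrt m$ and
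$\delta\sqrt m\le|w|\le3\delta\sqrt m$. If $z\in\Omega$ and $x-x_k$ is a
multiple of $w$, then $q_k=v^2/r_k^2$ with $v\in\Cc$ and $\im v=|w|$. Since
$|v^2-s^2|\ge|w|^2$ for real $s$, in that case
\begin{equation}\label{offcut}
\dist(q_k,\Rr_+)\ge\delta_1m,\qquad\delta_1=\delta^2/K^2 .
\end{equation}
Thus $|E_k(iw)|\ge c^mm^ma_k$ for some $w$ with $|w|=2\delta\sqrt m$, while
$|E_k|\le(C')^mm^ma_k$ on $\Omega$.

\medskip
{\bf ii) The maximal term.} Put
$\Psi(z)=\Lambda\big(|x|^2+(|w|-2\delta\sqrt m)^2\big)$, and let $(j,z_*)$
maximize $|E_k(z)|e^{-\Psi(z)}$ over all $k$ and $z\in\Omega$. By i), if
$\Lambda=\Lambda(d,\eta,K)$ is large, then
$\dist(z_*,\partial\Omega)\ge\delta\sqrt m/2$ and
\begin{equation}\label{Ej}
|E_j(z_*)|\ge c^mm^m\max a_k .
\end{equation}
Rotating $w$ changes neither $\Psi$ nor $\re q_k$, and $|P(q)|$ increases
strictly with $|\im q|$. Hence $z_*-x_j=ve$ for a real unit vector $e$ and
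some $v\in\Cc$ with $\im v\ge\delta\sqrt m$. In particular \eqref{offcut}
holds for $q_j(z_*)$, and $|E_j(z)|\ge e^{-C'\sqrt m}|E_j(z_*)|$ for
$|z-z_*|\le1$.

Suppose that $\dist(q_k(z_*),\Rr_+)\le\delta_1m/8$ and $|z-z_*|\le1$. By
\eqref{offcut}, a rotation of $w$ raises $|\im q_k(z)|$ from at most
$\delta_1m/4$ to at least $3\delta_1m/4$. This multiplies each $|q_k-\xi_i|$
by at least $1+c'$. By maximality, $|E_k(z)/E_j(z)|\le e^{-c'm}$. The sum of
these quotients tends to zero as $m\to\infty$, and we disregard such $k$.

For the other indices, $\log E_k$ is holomorphic in $|z-z_*|\le c'\sqrt m$,
with second derivatives $O(1)$. Its gradient at $z_*$ is
\[
\nu_k=2\chi(q_k)(z_*-x_k)/r_k^2=O(\sqrt m),\qquad\chi=P'/P-1 .
\]
Put $\theta_k=\nu_k-\nu_j$. The functions $\Psi$ and $\log|E_j|$ have the same
differential at $z_*$, and $\Psi$ has bounded second derivatives in $\Omega$.
So maximality gives
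$\log|E_k(z_*)/E_j(z_*)|+\re(\theta_k\cdot\zeta)\le C'|\zeta|^2$ for
$|\zeta|\le c'\sqrt m$. Taking for $\zeta$ a small multiple of
$\bar\theta_k$, we deduce
\begin{equation}\label{decay}
|E_k(z)/E_j(z)|\le C'e^{-c'|\theta_k|^2},\qquad|z-z_*|\le1 .
\end{equation}

The differential equation for $P$ gives $q\chi(\chi+1)+m=O(1)$ at $q=q_k$,
that is,
\begin{equation}\label{eik}
\tfrac14r_k^2\,\nu_k^2+\tfrac12\nu_k\cdot(z_*-x_k)+m=O(1).
\end{equation}
Thus $|\nu_k|\ge c'\sqrt m$ and $|\chi(q_k)|\ge c'$. Write $\nu_j=\nu e$. For
$k=j$, \eqref{eik} reads $r_j^2\nu/4+v/2+m/\nu=O(m^{-1/2})$, so
$|\im\nu|\ge c'\sqrt m$. Subtracting \eqref{eik} for $j$ from \eqref{eik} for
$k$ and dividing by $\nu$ gives
\[
\tfrac12(r_k^2-r_j^2)\nu-(x_k-x_j)\cdot e=O(|\theta_k|+m^{-1/2}).
\]
The component of $\theta_k$ orthogonal to $e$ is
$-2\chi(q_k)r_k^{-2}(x_k-x_j)^\perp$. Taking imaginary parts in the last
display, and using \eqref{sep} to absorb $m^{-1/2}$, we obtain
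\begin{equation}\label{inj}
|x_k-x_j|+\sqrt m\,|r_k-r_j|\le C'|\theta_k| .
\end{equation}

\medskip
{\bf iii) Passing to the limit.} We claim that
$\max_{|z-z_*|\le1}|\Delta^mS/E_j|\ge c'$ for large $m$. Together with
\eqref{Ej} this proves \eqref{goal}. Suppose instead that the maximum tends to
zero along a sequence of examples with $m\to\infty$. We may assume that $e$ is
the first coordinate vector. By \eqref{inj}, $O(\rho^d)$ indices have
$|\theta_k|\le\rho$, for $\rho\ge1$. When $\theta_k$ stays bounded,
\eqref{inj} also gives $q_k-q_j=O(\sqrt m)$, so the Hessians of $\log E_k$ and
$\log E_j$ differ by $O(m^{-1/2})$ on $|z-z_*|\le1$. By \eqref{decay} and a
diagonal argument we reach an identity
\[
\sum b_ke^{\theta_k\cdot\zeta}=0,\qquad\zeta\in\Cc^d,
\]
with $b_j=1$, $\theta_j=0$ and $|b_k|\le C'e^{-c'|\theta_k|^2}$. The limits
$X_k$ of $x_k-x_j$ are uniformly discrete in $\Rr^d$, because
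$r_k-r_j\to0$. Moreover $|X_k|\le C'|\theta_k|$, and
$\theta_k^\perp=\kappa X_k^\perp$ for a fixed complex number $\kappa\ne0$.

Put $\zeta^\perp=i\sigma/\kappa$ and take the mean value over
$\sigma\in\Rr^{d-1}$. Only the terms with $X_k^\perp=0$ survive. Their
exponents $\theta_k$ are complex numbers, $O(\rho)$ of which have modulus at
most $\rho$, and $\sum b_k\theta_k^n=0$ for all $n\ge0$. The product
$\Pi(\theta)=\prod_{k\ne j}(1-\theta^2/\theta_k^2)$ over these indices has
exponential type, so its Taylor series may be summed against $\{b_k\}$. This
gives $0=\sum b_k\Pi(\theta_k)=1$, a contradiction.
\end{proof}

\subsection{Second Step}

We need some standard estimates (compare \cite{B}).

\begin{lem}\label{psh}
Let $H\not\equiv0$ be entire, $x\in\Rr^d$, $Q=D(x,\rho)\cap\Rr^d$,
$\omega=\M(H;x,2\rho)-\M(H;x,\rho)$ and $0<\theta\le1/2$. Then
\begin{enumerate}[\rm(a)]
\item $\avg Q\big(\M(H;x,2\rho)-\log|H|\big)\le C\omega$,
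\item $\avg Q\big(\M(H;y,\theta\rho)-\log|H(y)|\big)\,dy\le C\theta^{1/2}\omega$,
\item $\M(H;y,\theta\rho)\ge\M(H;x,2\rho)-C\omega\log(1/\theta)$ for $y\in Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $x=0$ and $\rho=1$. If $v\ge0$ is superharmonic in the disc $|\zeta|<2$
and $|a|\le1$, then
\[
\int_{-1}^1v\le Cv(a),\qquad
\int_{-1}^1\Big(v(s)-\inf_{|\zeta|\le\theta}v(s+\zeta)\Big)ds
\le C\theta^{1/2}\int_{-1}^1v .
\]
Indeed, by the Riesz representation it suffices to check Green and Poisson
kernels, and $\int_{-1}^1\log(1+\theta/|s-s_0|)\,ds\le C\theta^{1/2}$ for all
$s_0\in\Cc$. Now let $v=\M(H;0,2)-\log|H|$. The first inequality, used in each
variable, gives (a). For (b), apply the second one in the $i$-th variable to
the infimum of $v$ over shifts of size at most $\theta$ in the preceding
variables, and sum over $i$. By (a),
$\M(H;y,1/2)\ge\M(H;0,2)-C\omega$. Since $\M(H;y,1)\le\M(H;0,2)$, convexity
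gives (c).
\end{proof}

From now on $f$ is as in Theorem~\ref{jensen} and $R^2\ge1+\log M$. Put
$h_n=2^{-n}$, $Z_n=\{k:h_n\le r_k<2h_n\}$ and
\[
g_n=\sum_{r_k\ge h_n}c_kG_k,\qquad S_n=\sum_{k\in Z_n}|c_kG_k| .
\]
Let $\Sigma$ be a positive combination of Gaussians with $r_k\ge h_n$. Then
$\log\Sigma+4^n|x|^2$ is convex on $\Rr^d$, so
\begin{equation}\label{half}
\Sigma\ge e^{-4^n\rho^2}\,\Sigma(y)\quad\text{on half of the ball }B(y,\rho).
\end{equation}
With $\rho=h_n$, the hypothesis on $F$ therefore gives, for $n\ge0$,
\begin{equation}\label{poly}
\sum_{r_k\ge h_n}|c_k|G_k(x)\le CM4^{nd}(1+|x|)^{2d+6},
\end{equation}
and hence
\begin{equation}\label{upper}
\log(|g_n|+S_n)(z)\le C4^n(R+|z|)^2,\qquad z\in\Cc^d .
\end{equation}
In this step and the next we assume that
\begin{equation}\label{boot}
\M(g_n;0,R)\ge-A_14^nR^2,\qquad n\ge0 .
\end{equation}
The constant $A_1=A_1(d)$ will be fixed, and the assumption removed, in
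Section~\ref{endproof}. Define the loss and the gain at scale $n$ on $\Rr^d$ by
\[
U_n=\log(1+S_n/|g_n|),\qquad V_n=\log(1+S_n/|g_{n-1}|).
\]
Since $|g_{n-1}|\le|g_n|+S_n$,
\begin{equation}\label{balance}
\log|g_n|-\log|g_{n-1}|\ge\max(-U_n,\ V_n-2U_n).
\end{equation}

For a dyadic cube $Q$ of center $x_Q$ and side $\ell$ put
\[
\mu_n(Q)=\M(g_n;x_Q,\ell/2),\qquad
\omega_n(Q)=\log\max_{D(x_Q,2\ell)}(|g_n|+S_n)-\mu_n(Q).
\]
Note that $\omega_n(Q)$ bounds the number $\omega$ of Lemma~\ref{psh} for
$g_n$ and $Q$. Let $A=A(d)\ge1$ be large. A dyadic cube with $\ell\ge h_n$ is
\emph{$n$-large} if $\omega_n(Q)>A4^n\ell^2$, and \emph{$n$-regular} if no
strictly bigger dyadic cube containing it is $n$-large. The minimal
$n$-regular cubes are called \emph{$n$-windows}. Each of them is $n$-large or
has side $h_n$.

If $\ell\ge R+\dist(0,Q)$, then \eqref{upper}, \eqref{boot} and
Lemma~\ref{psh}(a), used in $D(0,2\ell)$, give $\omega_n(Q)\le C4^n\ell^2$. We
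take $A$ larger than this constant. Then the $n$-windows partition $\Rr^d$ and
satisfy
\begin{equation}\label{size}
\ell(Q)\le R+\dist(0,Q).
\end{equation}
In particular $W_R$ varies by a bounded factor on each window. Let
$\omega_n(x)$ and $N_n(x)$ be the functions equal to $\omega_n(Q)$ and
$4^n\ell(Q)^2$ on each $n$-window $Q$.

\begin{lem}\label{growth}
Let $Q$ be $n$-regular, $z\in\Cc^d$, $y\in Q$ and $k\in Z_n$. Then
\begin{gather}
\log(|g_n|+S_n)(z)\le\mu_n(Q)+C4^n\big(\ell(Q)^2+|z-x_Q|^2\big),\label{G}\\
\phi_k(y)\le\mu_n(Q)+4^n\big(C\ell(Q)^2-c|y-x_k|^2\big).\label{far}
\end{gather}
\end{lem}

\begin{proof}
Let $Q^i$ be the $i$-th ancestor of $Q$ and $N=4^n\ell(Q)^2$. For $i\ge1$ we
have $\mu_n(Q^{i+1})-\mu_n(Q^i)\le\omega_n(Q^i)\le A4^iN$, and
Lemma~\ref{psh}(a) gives $\mu_n(Q^1)\le\mu_n(Q)+CN$. So the left side of
\eqref{G} is at most $\mu_n(Q)+C4^iN$ on $D(x_Q,2^i\ell(Q))$, which proves
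\eqref{G}. For $0<s<1$, passing from $y$ to $y+s(x_k-y)$ increases $\phi_k$ by
at least $s4^{n-1}|y-x_k|^2$. Applying \eqref{G} at that point with a small
$s$ gives \eqref{far}.
\end{proof}

It follows from \eqref{G}, Lemma~\ref{psh}(a) and \eqref{size} that, on each
$n$-window $Q$,
\begin{equation}\label{basic}
\omega_n\le CN_n,\qquad N_n\le\omega_n\ \text{ if }N_n>1,\qquad
\avg QU_n\le CN_n,
\end{equation}
and that
\begin{equation}\label{initial}
\int\omega_nW_R\le C4^nR^2 .
\end{equation}
Also, if $Q$ is $n$-regular and the dyadic cube $Q'$ meets $Q$, then
\begin{equation}\label{chain}
\mu_{n-1}(Q')\le\mu_n(Q)+C4^n\big(\ell(Q)^2+\ell(Q')^2\big).
\end{equation}

\begin{lem}\label{osc}
There is $J=J(d)$ such that, for $n\ge J$,
\[
\int\omega_nW_R\le\frac12\int\omega_{n-J}W_R
+C\sum_{n-J<i\le n}\int(U_i+V_i)W_R .
\]
\end{lem}

\begin{proof}
The constants below do not depend on $J$. Put $g=g_{n-J}$, $\Sigma=\sum S_i$
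and $E=\sum(U_i+V_i)$, with sums over $n-J<i\le n$. Adding one scale at a time
we find $\log(1+\Sigma/|g|)\le E$ and $\log|g_n|\ge\log|g|-E$.

Let $Q$ be an $n$-window of side $\ell$ and $N=4^n\ell^2$. Put
$X=\max_{D(x_Q,3\ell)}|g|$ and $Y=\sup_{4Q}\Sigma$. By \eqref{half},
$\log(1+e^{-N}Y/X)\le\frac C{|Q|}\int_{6Q}E$. On $D(x_Q,2\ell)$ we have
$|g_n|+S_n\le X+2e^{4dN}Y$. For $s\ge1$ and $t\ge0$, $\log(1+st)$ is at most
$s\log(1+t)$ and at most $\log s+\log(1+t)$. Using the first bound if $N=1$
and the second if $N>1$, and $\mu_n(Q)\ge\avg Q\log|g_n|$, we get
\[
\omega_n(Q)\le\frac C{|Q|}\int_{6Q}E+\avg Q\log\frac X{|g|}
+(4d+2)N\,\mathbf 1_{N>1}.
\]
We may assume $A\ge8d+4$, so the last term is at most $\omega_n(Q)/2$. Hence
one of the following holds:
\[
\text{(I)}\quad\omega_n(Q)|Q|\le C\int_{6Q}E,\qquad
\text{(II)}\quad\omega_n(Q)|Q|\le4\int_Q\log\frac X{|g|}.
\]

Fix $\rho\ge R$ and consider the windows which meet $B(0,\rho)$. Those of type
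(I) contribute at most $C\int_{B(0,C\rho)}E$ to $\int\omega_n$. For those with
$N=1$ this follows from the bounded overlap of the cubes $6Q$. For the others
it follows from Vitali's covering lemma applied to the cubes $6Q$, since
$\omega_n(Q)$ is comparable to $4^n\ell(Q)^2$.

Let $Q$ be of type (II). Let $Q'$, of side $\ell'$, be the smallest
$(n-J)$-regular cube containing $Q$. By convexity and \eqref{G},
\[
\log X-\M(g;x_Q,\ell/2)\le\M(g;x_Q,6\ell')-\M(g;x_Q,\ell')\le C4^{n-J}\ell'^2 .
\]
So $\omega_n(Q)\le C4^{n-J}\ell'^2$ by (II) and Lemma~\ref{psh}(a). If $N>1$
this gives $\ell\le C2^{-J}\ell'$, which is trivially true if $N=1$. For large
$J$ we have $Q'\ne Q$, so $Q'$ is an $(n-J)$-window, and
$\log X\le\M(g;y,C2^{-J}\ell')$ for $y\in Q$. By Lemma~\ref{psh}(b), the
windows of type (II) inside $Q'$ contribute at most
$C2^{-J/2}\omega_{n-J}(Q')|Q'|$. In view of \eqref{size},
\[
\int_{B(0,\rho)}\omega_n\le C\int_{B(0,C\rho)}\big(E+2^{-J/2}\omega_{n-J}\big).
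\]
Multiply by $R^3\rho^{-d-4}$, integrate over $\rho>R$, and take $J$ large.
\end{proof}

\subsection{Third Step}

Let $0\le l<n$. In the notation of the first step, call a point $y\in\Rr^d$
\emph{$(l,n,m)$-flat} if
\begin{equation}\label{flat}
[g_n]_{h_n}+\sum_{h_n\le r_k<h_l}a_k\le3C_0^m\,[g_l]_{h_l}.
\end{equation}
This notion is invariant under translations, dilations and multiplication of
$f$ by a constant.

\begin{lem}\label{porous}
There is $L_0=L_0(d)$, and for each $B\ge64$ there is $J_1=J_1(d,B)\ge L_0$,
with the following property. Let $m\ge m_1(d,B,\eta)$ and $n\ge l+J_1$. Let
$P$ be a dyadic cube of side $\sqrt{Bm}\,h_l$ which is $i$-regular for
$l\le i\le l+L_0$. Then some dyadic subcube of $P$ of side $2^{-J_1}\ell(P)$
contains no $(l,n,m)$-flat point.
\end{lem}

\begin{proof}
Normalize so that $h_l=1$, $x_P=0$ and $\mu_l(P)=0$. Constants $C_B$ depend
only on $d$ and $B$. By \eqref{G}, $|g_l(z)|\le e^{C_Bm+C|z|^2}$, so the right
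side of \eqref{flat} is at most $e^{C_Bm}$ for $y\in P$. By \eqref{chain},
\eqref{G} and Lemma~\ref{psh}(a),
\begin{equation}\label{lower}
\sup_{P/8}|g_{l+L_0}|\ge e^{-C_Bm}.
\end{equation}
Let $L=L(d,B)$ be a large perfect square. Choose $J_1$ so that
$\delta:=2^{-J_1}\ell(P)\le4^{-L}\sqrt m$. Factors depending on $L$ and $\eta$
will be absorbed by taking $m$ large. Assume that every dyadic subcube of side
$\delta$ contains a flat point. We will contradict \eqref{lower}.

\medskip
{\bf i) The terms with $2^{-L}\le r_k<1$.} At a flat point $y\in P$ we have
$\phi_k(y)\le C_Bm$, since $s_k\le1$. For $x\in\frac34P$ there is a flat
$y\in P$ with $|y-x_k|\le\max(|x-x_k|,\sqrt d\,\delta)$. So $\phi_k\le C_Bm$
on $\frac34P$. Given $x\in\frac12P$, move towards $x_k$ by the distance
$\min(|x-x_k|,r_k\sqrt m)$. With $R_k=|x-x_k|/r_k$, this gives
\begin{equation}\label{inside}
\phi_k(x)\le C_Bm-R_k\min(R_k,\sqrt m),\qquad x\in\tfrac12P .
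\end{equation}
Summing, $|g_{l+L}|\le e^{C_Bm}$ on $D(y,2^{-L}\sqrt m)$ for all
$y\in\frac13P$.

\medskip
{\bf ii) The sum $g_{l+L}$ is small on $\frac14P$.} Let $x\in\frac14P$, and
take a flat $y$ with $x\in D(y,\delta)$. By Cauchy's estimates, the Taylor
polynomial of degree $2m-1$ at $y$ of an entire function $H$ has modulus at
most $2m[H]_\sigma\max(\sigma,4^{-L})^{2m}$ at $x$. Apply this to each term of
\[
g_{l+L}=g_n-\sum_{h_n\le r_k<2^{-L}}c_kG_k,
\]
with $\sigma=h_n$ or $\sigma=s_k$. By \eqref{one} and \eqref{flat}, the Taylor
polynomial of $g_{l+L}$ is at most $e^{C_Bm}4^{-Lm}$ at $x$. By i), the
remainder has the same bound. Thus $|g_{l+L}|\le e^{(C_B-L)m}$ on $\frac14P$.

Let $S$ be the sum of the terms with $2^{-L}\le r_k<1$ and
$|c_k|\le e^{L^3m}$. The other terms in this range of widths have
$R_k\ge L^{3/2}\sqrt m/2$ on $\frac12P$. By \eqref{inside}, their moduli add
up to at most $e^{-Lm}$ there. Hence $|g_l+S|\le e^{(C_B-L)m}$ on $\frac14P$.

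\medskip
{\bf iii) Smoothing.} Put $s=L^{-2}$. Let $H_1$ and $H_2$ be the convolutions
of $g_l+S$ and $g_l$ with $(\pi s^2)^{-d/2}e^{-z^2/s^2}$. Then
$H_1-H_2=\sum c_k'G_k'$, where $G_k'$ has center $x_k$ and width
$r_k'=(r_k^2+s^2)^{1/2}$, and $c_k'=c_k(r_k/r_k')^d$. The new points are
separated, with a constant depending on $\eta$ and $L$.

Fix $x\in\frac18P$. For $z\in D(x,s\sqrt m)$, the imaginary part of $z$
enlarges the kernel by at most $e^{dm}$. The part of the integral defining
$H_1(z)$ that comes from outside $\frac14P$ is at most $e^{(2L^3-cL^4)m}$. So
$|H_1|\le e^{(C_B-L)m}$ on $D(x,s\sqrt m)$.

We apply Lemma~\ref{nocancel} at the point $x$, with $m'=\sqrt L\,m$ in place
of $m$, $\sigma_1=L^{-9/4}$, $\sigma_2=1$ and $K=K(L)$. For large $L$,
\[
[H_1]_{\sigma_1}\le L^{9m'/2}e^{(C_B-L)m}\le1,\qquad
[H_2]_1\le e^{C_Bm+Cm'}\le C^{m'}.
\]
Therefore $\sum|c_k'|G_k'(x)(r_k')^{-2m'}\le C_1^{m'}$, where $C_1$ depends
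only on $d$. Fix $L_0$ with $4^{L_0}\ge2e^2C_1$; we may assume
$s\le2^{-L_0}$. Then the terms with $r_k<2^{-L_0}$ satisfy
$\sum|c_k'|G_k'(x)\le e^{-2m'}$. Since $|c_k|G_k\le C(L)|c_k'|G_k'$ on
$\Rr^d$, part ii) gives $|g_{l+L_0}(x)|\le e^{-\sqrt L\,m}$. For large $L$
this contradicts \eqref{lower}.
\end{proof}

\begin{lem}\label{loss}
For $0<\epsilon<1/2$ there is $T=T(d,\epsilon)\ge1$ such that, for all
$n_*>T$,
\[
\sum_{T<n\le n_*}\int U_nW_R\le
C\epsilon\sum_{0\le n\le n_*}\int\omega_nW_R+C(\epsilon,\eta)\,b .
\]
\end{lem}

\begin{proof}
We shall choose, in this order, a small negative power $\gamma$ of $4$,
integers $T_1<T$, and a large number $N_0$. The first three depend on $d$ and
$\epsilon$, and $N_0$ also on $\eta$. Let $Q$ be an $n$-window, $n>T$, and
$N=4^n\ell(Q)^2$.

\medskip
{\bf i) Windows with $N\le N_0$.} Put $\sigma=e^{-\mu_n(Q)}\sup_QS_n$. If
$\sigma$ is small, take $\theta=\sigma^{c/N_0}$. Lemma~\ref{psh}(c) gives
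$\M(g_n;y,\theta\ell(Q)/2)\ge\mu_n(Q)+\frac12\log\sigma$ for $y\in Q$, so
\[
U_n(y)\le\sqrt\sigma+\M(g_n;y,\theta\ell(Q)/2)-\log|g_n(y)| .
\]
By Lemma~\ref{psh}(b), $\avg QU_n\le C(N_0)\sigma^\kappa$ for some
$\kappa=\kappa(N_0)\in(0,1)$. By \eqref{basic} this also holds when $\sigma$
is not small. By \eqref{far},
\[
\sigma^\kappa\le C(N_0)\sum_{k\in Z_n}e^{-c\kappa4^n|x-x_k|^2},\qquad x\in Q .
\]
So these windows, over all $n$, contribute at most
$C(N_0)\sum_{r_k\le1}r_k^dW_R(x_k)\le C(N_0)b$.

\medskip
{\bf ii) Reduction to bad windows.} Let $N>N_0$. By \eqref{basic}, the windows
with $\avg QU_n\le\epsilon N$ are harmless. Assume the opposite inequality and
put $m=\gamma N$. If $\gamma$ is small, Lemma~\ref{psh}(b) shows that the mean
over $Q$ of $\M(g_n;y,\sqrt m\,h_n)-\log|g_n(y)|$ is at most $\epsilon N/2$.
Hence there is $y=y_Q\in Q$ with
\begin{equation}\label{lossy}
\log S_n(y)\ge\M(g_n;y,\sqrt m\,h_n)+\epsilon N/3 .
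\end{equation}
We also require $e^{\epsilon/3\gamma}\ge16C_0$. By Lemma~\ref{psh}(c),
\begin{equation}\label{notsmall}
\M(g_n;y,\sqrt m\,h_n)\ge\mu_n(Q)-C(\epsilon)m .
\end{equation}
Call $Q$ \emph{bad} if moreover
\begin{equation}\label{bad}
\sum_{n-\tau\le i<n}N_i(y)\le\tau N/\epsilon\qquad
\text{for }\tau=T_1\text{ and for }\tau=T .
\end{equation}
Suppose that \eqref{bad} fails for one $\tau$. The indices with $N_i(y)\ge N$
then contribute at least $\tau N/(2\epsilon)$ to the sum, and for them the
$i$-window through $y$ contains $Q$. So
$N\le\frac{2\epsilon}\tau\sum_{n-\tau\le i<n}\omega_i$ on $Q$. By
\eqref{basic}, these windows are also harmless. Only the bad windows remain.

\medskip
{\bf iii) Bad windows contain flat points.} Let $Q$ be bad, $y=y_Q$, and let
$Q_i$ be the $i$-window containing $y$. By \eqref{chain},
\begin{equation}\label{levels}
\mu_i(Q_i)\le\mu_n(Q)+C\sum_{n-T\le j\le n}N_j(y),\qquad n-T\le i\le n .
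\end{equation}
Let $n-T\le l<n$, and normalize so that $h_l=1$ and $\mu_n(Q)=0$. By
\eqref{far}, \eqref{bad} and \eqref{levels}, Lemma~\ref{nocancel} applies to
$g_n-g_l$ with a large $K=K(\epsilon,T)$. With
$\mathcal X=\sum_{h_n\le r_k<h_l}a_k$, it gives
\[
\mathcal X\le C_0^m\big([g_n]_{h_n}+[g_l]_{h_l}\big)+e^{-Km}.
\]
On the other hand, \eqref{lossy} gives
$\mathcal X\ge(2h_n)^{-2m}S_n(y)\ge(4C_0)^m[g_n]_{h_n}$. By \eqref{notsmall}
we also have $\mathcal X\ge4e^{-Km}$. Hence $y$ is $(l,n,m)$-flat for every
such $l$.

Use \eqref{flat} with $l=n-T$. Bound its left side from below by
\eqref{notsmall}, and its right side from above by \eqref{G} and
\eqref{levels}. This yields
\[
Tm\le C(\epsilon)m+C\sum_{n-T\le i<n}N_i(y).
\]
By \eqref{bad}, the last $T_1$ terms add up to at most
$T_1m/(\epsilon\gamma)$. Take $T=C_2T_1$ with $C_2=C_2(d,\epsilon)$ large.
Then
\begin{equation}\label{ancestor}
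N_i(y)\ge cm\qquad\text{for some }i\text{ with }n-T\le i<n-T_1 .
\end{equation}

\medskip
{\bf iv) Bad windows are rare.} Fix $n$ and $N$, and let $\mathcal B$ be the
union of the corresponding bad windows. Let $B\ge64$ be a power of $4$ with
$B\ge4(L_0+1)/(\epsilon\gamma)$, and take $J_1$ from Lemma~\ref{porous}. Call
a dyadic cube \emph{porous} if one of its subcubes $J_1$ generations below
misses $\mathcal B$.

Let $Q\subset\mathcal B$ be a bad window. By \eqref{bad}, at most
$T_1/(4(L_0+1))$ indices $i\in[n-T_1,n)$ have $N_i(y_Q)>Bm$. So for all but
$T_1/4$ of the indices $l\in[n-T_1,n-J_1]$, the ancestor of $Q$ of side
$\sqrt{Bm}\,h_l$ satisfies the hypotheses of Lemma~\ref{porous}. That ancestor
is porous: the subcube given by the lemma has side at least $\ell(Q)$, and
every window of $\mathcal B$ contains an $(l,n,m)$-flat point.

Let $Q^*$ be an $i$-window with $N_i\ge cm$ and $n-T\le i<n-T_1$. All but
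$C(\epsilon)$ of the above ancestors are smaller than $Q^*$. So, if $T_1$ is
large, every point of $\mathcal B\cap Q^*$ lies in at least $T_1/2$ porous
subcubes of $Q^*$. At least $T_1/(2J_1)$ of them have generations in one
residue class modulo $J_1$. Within such a class, each porous cube loses the
proportion $2^{-dJ_1}$ of its measure before the next one occurs. Therefore
\[
|\mathcal B\cap Q^*|\le\vartheta|Q^*|,\qquad
\vartheta=J_1(1-2^{-dJ_1})^{T_1/(2J_1)} .
\]
By \eqref{ancestor} the cubes $Q^*$ cover $\mathcal B$. So \eqref{basic} gives
\[
\int_{\mathcal B}U_nW_R\le
C\vartheta N\sum_{n-T\le i<n}\int_{\{N_i\ge c\gamma N\}}W_R .
\]
Summing over the powers $N>N_0$ of $4$, and then over $n$, we get at most
$C\vartheta\gamma^{-1}T\sum_{i\le n_*}\int\omega_iW_R$. Since $T=C_2T_1$ and
$\vartheta$ decays exponentially in $T_1$, we can choose $T_1$ so that
$\vartheta\gamma^{-1}T\le\epsilon$.
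\end{proof}

\subsection{End of the Proofs}\label{endproof}

\begin{proof}[Proof of Theorem~\ref{jensen}]
We first treat the initial scales, without assuming \eqref{boot}. Fix $T$, let
$0\le n\le T$, $R^2\ge C(\eta,T)\log M$ and $m=\lfloor R^2\rfloor$. Let
$L=L(d)$ be large. By \eqref{poly}, Lemma~\ref{nocancel} applies at $y=0$ with
$H_1=g_n$, $\sigma_1=1$, $H_2=g_{-L}$ and $\sigma_2=2^L$, and
$[H_2]_{\sigma_2}\le C^m4^{-Lm}$. Since $a_0=1$, we get
\[
\M(g_n;0,R)\ge-CR^2,\qquad0\le n\le T .
\]
By \eqref{upper} and Lemma~\ref{psh}(a), used in $D(0,\rho)$ for $\rho\ge R$,
it follows that $I_n:=\int\log|g_n|\,W_R$ satisfies $I_T\ge-C4^TR^2$. Suppose
that
\begin{equation}\label{aim}
I_n\ge I_T-2\cdot4^TR^2,\qquad n>T .
\end{equation}
Then \eqref{upper} gives $\M(g_n;0,R)\ge-C_34^nR^2$ for all $n\ge0$, where
$C_3$ depends on $d$ but not on $T$ or $A_1$. We fix $A_1=2C_3$.

Conversely, assume \eqref{boot}, and let $n_*>T$. Write
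$\mathcal U=\sum_{T<n\le n_*}\int U_nW_R$, and define $\mathcal V$ in the same
way. Lemma~\ref{osc} for $n\ge T+J$ and \eqref{initial} for smaller $n$ give
\[
\sum_{0\le n\le n_*}\int\omega_nW_R\le C(\mathcal U+\mathcal V+4^TR^2).
\]
Insert this in Lemma~\ref{loss} and fix a small $\epsilon=\epsilon(d)$, which
also fixes $T$. We obtain
\[
2\,\mathcal U\le\mathcal V+4^TR^2+C(\eta)b\le\mathcal V+2\cdot4^TR^2 .
\]
By \eqref{balance}, this proves \eqref{aim}.

Thus \eqref{boot} implies itself with $A_1/2$ in place of $A_1$. Multiply the
coefficients with $r_k<h_T$ by a parameter $\lambda\in[0,1]$. The hypotheses
of the theorem are preserved, and \eqref{boot} holds for $\lambda=0$. There
are only finitely many different partial sums, and $\M(g_n;0,R)$ is continuous
in $\lambda$. So \eqref{boot} holds for $\lambda=1$, and hence so does
\eqref{aim}. Finally, $g_n=f$ for large $n$.
\end{proof}

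\begin{proof}[Proof of the sufficiency in Theorem~\ref{main}]
Put
\[
\langle g\rangle_j=\Big(\int|g(x_j+r_jx)|^{1/2}W_1(x)\,dx\Big)^2 .
\]
On $B(x_j,r_j)$, the Hardy--Littlewood maximal function of $|g|^{1/2}$ is at
least $c\langle g\rangle_j^{1/2}$. By \eqref{carl}, Carleson's embedding
theorem \cite[Ch.~II, \S2]{St} and the maximal theorem in $L^{2p}$,
\begin{equation}\label{embed}
\sum r_j^d\langle g\rangle_j^p\le C(p)\,\Gamma\|g\|_p^p,\qquad1\le p<\infty .
\end{equation}
Let $f=\sum c_kG_k$ be a finite sum, $F=\sum|c_k|G_k$ and $M\ge2$. If
$\langle F\rangle_j<M|c_j|$, Theorem~\ref{jensen} applies to
$f(x_j+r_jx)/c_j$ with $b=2^d\Gamma$. Since $W_R\le R^3W_1$, the
arithmetic--geometric mean inequality then bounds $\langle f\rangle_j$ from
below. So in all cases
\begin{equation}\label{local}
|c_j|\le M^{-1}\langle F\rangle_j+e^{C(\eta)(\Gamma+\log M)}\langle f\rangle_j .
\end{equation}
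Multiply by $r_j^d$, sum, and use \eqref{embed} and
$\|F\|_1=\pi^{d/2}\sum|c_j|r_j^d$. If $M$ is a large multiple of $\Gamma$, the
term with $F$ is absorbed. This gives \eqref{dual} with
$A_0=e^{C(\eta)\Gamma}$.
\end{proof}

\section{Equivalent conditions}\label{equiv}

\begin{prop}
Let $1\le p<\infty$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item The sequence $\{p_k\}$ satisfies \eqref{sep} and \eqref{carl}.
\item The quantities $\|\sum c_kG_k\|_p^p$ and $\sum|c_k|^pr_k^d$ are
comparable, uniformly over all finite sums.
\end{enumerate}
\end{prop}

\begin{proof}
For $p=1$ this is Theorem~\ref{main}. Let $p>1$ and assume (a). The upper
estimate in (b) is the dual of Carleson's embedding in $L^{p'}$. Applying it
to $F$, the lower estimate follows from \eqref{embed} and \eqref{local} with
$M$ large. Now assume (b). The lower estimate for $G_j-G_k$ gives \eqref{sep}.
For finitely many indices with $x_k\in Q$ and $r_k\le\ell(Q)$, H\"older's
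inequality gives
\[
\sum r_k^d\le C\int_{3Q}\sum G_k\le C'|Q|^{1/p'}\Big(\sum r_k^d\Big)^{1/p},
\]
with $C'$ depending on the constant in (b). This is \eqref{carl}.
\end{proof}

For $p=2$ this describes the Riesz sequences of spherical Gaussians. For $p=1$
it says that the weights of a Gaussian mixture with components in $\{K_k\}$
depend Lipschitz continuously on its density, however many components occur.

The exponential bound in Theorem~\ref{main} is sharp for small $\eta$. Choose
$a>0$ so small that $\pi^{-d/2}a^d\sum_{\nu\in\mathbb Z^d}e^{-|x-a\nu|^2}$
differs from $1$ by at most $1/4$. If $g$ is a Schwartz function and $h$ is
small, a finite part of the series
$\pi^{-d/2}a^d\sum g(ah\nu)e^{-|x-ah\nu|^2/h^2}$ approximates $g$ in $L^1$
within $\|g\|_1/2$. Start with $g=e^{-|x|^2}$ and repeat this $n$ times on the
remainders, at least halving $h$ each time. The points used are separated with
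a constant independent of $n$, and $\Gamma\le Cn$. But \eqref{dual} forces
$A_0\ge2^n$.

\section{An interpolation problem for positive temperatures}\label{secpos}

\begin{proof}[Proof of Theorem~\ref{pos}]
Here constants may also depend on $\eta$, $M$ and $\alpha$, but not on $n$.
When $n$ is fixed we normalize $x_n=0$, $r_n=1$, and define $Z_l$ as before.

Assume that $\{p_k\}$ is interpolating, and let $u\in\T^+$ interpolate the
values $w_k=2^{\varepsilon\beta(p_k,p_n)}\ge r_k^{-\varepsilon}$. By Widder's
theorem (see \cite{W}), $u$ is the heat extension of a positive measure $\mu$,
and $\int e^{-|x|^2}d\mu=\pi^{d/2}$. If $r_k\le1/2$, then
$e^{-2|x_k|^2}G_k(x)\le e^{-|x|^2}G_k(x)^{1/2}$. By separation,
$\sum_{k\in Z_l}G_k^{1/2}\le C$. Integrating against $\mu$, we get
\[
\sum_{k\in Z_l}r_k^de^{-2|x_k|^2}\le C2^{-\varepsilon(l-1)},\qquad l\ge2 .
\]
Separation also gives $\sum_{k\in Z_l}r_k^de^{-|x_k|^2/2}\le C$ for $l\ge0$.
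By H\"older's inequality,
$\sum_{k\in Z_l}r_k^de^{-|x_k|^2}\le C2^{-\varepsilon(l-1)/3}$. So
\eqref{dens} holds when $(1-\alpha)d<\varepsilon/3$.

Now assume \eqref{dens}. Vitali's covering lemma, applied to the balls
$B(x_k,r_k)$, shows that \eqref{carl} holds. By Theorem~\ref{main}, the
operator $\mathcal Sh=\{\int hK_n\}$ maps real $L^\infty$ onto real
$\ell^\infty$.

Let $k(x)$ be the first index which maximizes $G_k(x)/r_k$. We claim that it
exists for almost every $x$ and that
\begin{equation}\label{expint}
\int e^{c\beta(p_{k(x)},p_n)}K_n(x)\,dx\le C\qquad\text{for all }n .
\end{equation}
Fix $n$. Only the indices with $\log r_k+|x-x_k|^2/r_k^2\le|x|^2$ compete with
$n$ at $x$. By separation, finitely many of them have $r_k\ge1$, and these
satisfy $\beta(p_k,p_n)\le C(1+|x|^2)$. Finitely many lie in each $Z_l$,
$l\ge1$, and these satisfy $\beta(p_k,p_n)\le C(l+|x|^2)$. Let $E_l$ be the
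set of points with a competitor in $Z_l$, and let $\sigma>0$ be small. If
$x\in E_l$ and $|x|^2\le\sigma l$, the competitor has
$|x-x_k|\le\sqrt{2l}\,r_k$ and $|x_k|^2\le2\sigma l+C$. By \eqref{dens} there
are at most $C2^{\alpha dl}e^{2\sigma l}$ such indices. Hence
\[
\int_{E_l}K_n\le Ce^{-\sigma l/2}+Cl^{d/2}2^{-(1-\alpha)dl}e^{2\sigma l}
\le Ce^{-cl}.
\]
The claim follows from the Borel--Cantelli lemma and the Cauchy--Schwarz
inequality.

Let $\{w_k\}$ satisfy \eqref{lip} with a small $\varepsilon$, and put
$v(x)=w_{k(x)}$. By \eqref{expint}, $\int|v/w_n-1|K_n\le C\varepsilon$. As in
\cite[\S3.3]{BN}, we correct $v$ by a factor $1+h$. The operator
$\mathcal S'h=\{w_n^{-1}\int hvK_n\}$ satisfies
$\|\mathcal S'-\mathcal S\|\le C\varepsilon$. So it is onto, with a constant
independent of $\{w_k\}$ and of the small number $\varepsilon$. Since
$\|1-\mathcal S'1\|_\infty\le C\varepsilon$, we can solve
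$\mathcal S'(1+h)=1$ with $\|h\|_\infty\le1/2$. By \eqref{expint},
$\int v^2K_n<\infty$, so the heat extension of $(1+h)v$ exists for
$t<\frac43\sup t_n$. It belongs to $\T^+$ and takes the value $w_n$ at $p_n$.
\end{proof}

\section{A uniqueness theorem}\label{uniq}

Theorem~\ref{jensen} does not need the full strength of \eqref{carl}. A
Blaschke condition is enough for uniqueness.

\begin{thm}
Let $\{p_k\}$ be separated, and assume either \eqref{carl} or
$\sum r_k^d<\infty$. If $\sum|c_k|r_k^d<\infty$ and $f=\sum c_kG_k$ vanishes
on a subset of $\Rr^d$ of positive measure, then every $c_k$ is zero.
\end{thm}

\begin{proof}
Otherwise we may normalize $x_0=0$ and $r_0=c_0=1$. Since
$F=\sum|c_k|G_k$ is integrable, the partial sums $f_n$ converge to $f$ almost
everywhere. Theorem~\ref{jensen} applies to them with $M$, $b$ and $R$
independent of $n$. As $\log^+|f_n|\le F$, the integrals
$\int\log^-|f_n|\,W_R$ are bounded. By Fatou's lemma
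$\int\log^-|f|\,W_R<\infty$, so $f\ne0$ almost everywhere.
\end{proof}

\end{document}
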